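\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{times}
\numberwithin{equation}{section}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fro}{\mathfrak{o}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\def\reg{\mathrm{reg}}

\begin{document}
\title[Isolated symplectic varieties]{Supersingular quotients and isolated complex symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct complex projective irreducible symplectic varieties of dimensions 4, 6 and 8 which cannot be reached from a hyperk\"ahler manifold, an abelian variety or a Lagrangian fibration by any sequence of deformations, birational maps, and quasi-\'etale covers and quotients. They are lifts from characteristic $p$ of quotients by group actions which have no projective lift. The fourfolds come from the square of a supersingular K3 surface and the groups $\PSL(3,\bbF_4)\cdot 2$. The other two varieties come from supersingular abelian varieties and the non-crystallographic Coxeter groups $H_3$ and $H_4$.
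\end{abstract}
\maketitle

\section{Introduction}

The simple group $M_{21}=\PSL(3,\bbF_4)$ is missing from Mukai's list \cite{Mu} of finite groups acting symplectically on complex K3 surfaces. Dolgachev and Kond\=o \cite{DKo} found it on a supersingular K3 surface in characteristic 2, and it is now known to occur in infinitely many characteristics \cite{DKe}, \cite{OS}. We shall see that such exceptional actions produce new varieties over $\bbC$.

A {\it symplectic variety} is a normal compact K\"ahler variety whose smooth locus carries a symplectic form that extends to a resolution. A finite cover is {\it quasi-\'etale} if it is \'etale in codimension one. A symplectic variety is {\it irreducible} if its form generates the algebra of reflexive forms on every quasi-\'etale cover. Let us call two projective symplectic varieties {\it commensurable} if they are joined by a chain of projective symplectic varieties in which any two neighbours are
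\begin{itemize}
\item[(1)] fibres of a locally trivial family of symplectic varieties over a connected base, or
\item[(2)] birational, or
\item[(3)] related by a quasi-\'etale map, in either direction.
\end{itemize}
This allows crepant resolutions, contractions, terminalizations of finite symplectic quotients and, by \cite{N2}, smoothings. The irreducible symplectic varieties constructed so far are moduli spaces of sheaves, compactified Lagrangian fibrations, and terminalizations of quotients (see \cite[\S 1.1]{BGMM}). All those known to us are commensurable with a smooth variety or with a variety that has a Lagrangian fibration.

Let $p>17$ be a prime modulo which neither 5 nor 21 is a square, for example $p=23$. Put $k=\overline{\bbF}_p$, let $W$ be its ring of Witt vectors, and fix an embedding $W\subset\bbC$. In section \ref{quot} we describe five pairs $(M,G)$ over $k$:
\begin{itemize}
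\item[(a)] $M$ is the square of a supersingular K3 surface and $G$ is one of three groups $M_{21}\cdot 2$;
\item[(b)] $M$ is a supersingular abelian variety of dimension 6 or 8 and $G$ is the Coxeter group $H_3$ or $H_4$.
\end{itemize}

\subsection{Main Theorem}\label{main}
{\it For each of the five pairs, $M/G$ is the special fibre of a flat projective scheme over $W$ whose complex fibre $Y$ has the following properties:
\begin{itemize}
\item[(i)] $Y$ is an irreducible symplectic variety with $\bbQ$-factorial terminal singularities;
\item[(ii)] $b_2(Y)=3$, and $Y$ has no non-trivial quasi-\'etale cover;
\item[(iii)] every projective symplectic variety commensurable with $Y$ is singular and has Picard number one. In particular, $Y$ is not commensurable with a hyperk\"ahler manifold, an abelian variety, or a variety with a Lagrangian fibration.
\end{itemize}
No two of the five varieties $Y$ are commensurable.}

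\medskip
Part (ii) answers the first question in \cite[\S 1.4]{BGMM}, with the algebraic fundamental group in place of the topological one.

The quotients in (a) follow a construction of Fujiki \cite{F}, studied further by Menet \cite{Me}. Those in (b) imitate the Kummer construction for Weyl groups \cite{AW}. For abelian surfaces, symplectic groups peculiar to characteristic $p$ go back to Katsura \cite{Ka}. The group $M_{21}$ also acts on a complex hyperk\"ahler fourfold, and the quotient is studied in \cite{DKPW}; that example is commensurable with a manifold by construction. Our deformation of $M/G$ is a global, mixed characteristic form of the Calogero--Moser deformation of Etingof and Ginzburg \cite{EG}, \cite{E}. The main new point is that the polarization selects one member of this deformation, and that this member is in characteristic zero.

\section{The five quotients}\label{quot}

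\subsection{Known facts}\label{known}
Let $X$ be the supersingular K3 surface over $k$ with Artin invariant 1. Since $p>11$, a finite group of symplectic automorphisms of $X$ has order prime to $p$. Each of its non-trivial elements has as many fixed points as an element of the same order in $M_{23}$ has on 24 letters \cite{DKe}. A group of order prime to $p$ occurs if and only if it embeds in $M_{23}$ with at least five orbits, or with four orbits whose lengths have a non-square product modulo $p$ \cite[Theorem 1.1]{OS}.

The orbits of $\Gamma=M_{21}$ have lengths $1,1,1,21$, so we can fix a symplectic action of $\Gamma$ on $X$. It is a maximal finite symplectic group. Indeed, $\Gamma$ has no non-trivial action on fewer than 21 letters, so an overgroup in $M_{23}$ with at least four orbits fixes three letters.

By the Lefschetz formula $H^2(X,\bbQ_\ell)^\Gamma$ has dimension 2. As $\Pic(X)$ has rank 22 and $p\nmid|\Gamma|$, the same holds for crystalline and de Rham cohomology. The spaces $H^0(\Omega^2_X)$ and $H^2(\calO_X)$ use up both dimensions. Hence
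\begin{equation}\label{h11}
H^1(X,\Omega^1_X)^\Gamma=0.
\end{equation}
We also recall that $H^0(X,\Omega^1_X)=0$ \cite{RS}.

\subsection{The fourfolds}
Let $\theta$ be one of the three involutions
\[g\mapsto {}^t\bar g^{-1},\qquad g\mapsto \bar g,\qquad g\mapsto {}^tg^{-1}\]
of $\Gamma$. The first and the last exchange the points and the lines of the plane over $\bbF_4$. Let $G=\Gamma\rtimes\langle\theta\rangle$ act on $M=X\times X$ by
\[g(x,x')=(gx,\theta(g)x'),\qquad \theta(x,x')=(x',x).\]
It preserves the sum $\omega$ of the 2-forms of the factors. The involutions in $G\setminus\Gamma$ form a single conjugacy class, with $\nu=280$, $120$ and $336$ elements respectively \cite{Atlas}. They generate $G$. The fixed locus of each is the graph of an automorphism of $X$. All other non-trivial elements have finitely many fixed points.

\subsection{The Coxeter groups}
The prime $p$ is inert in $\fro=\bbZ[\frac{1+\sqrt5}{2}]$. Let $\chi$ and $\chi'=\chi^p$ be the two homomorphisms $\fro\to k$, and let $E$ be a supersingular elliptic curve. The Lie algebra of $E\otimes\fro$ is $\chi\oplus\chi'$. Let $A$ be the quotient of this surface by the subgroup $\boldsymbol\alpha_p$ with Lie algebra $\chi'$. On Lie algebras the isogeny has kernel $\chi'$, and its cokernel is the Frobenius twist $\chi$ of the kernel. So $\fro$ acts on $\Lie A$ by the scalar $\chi$. It therefore acts on $H^1(A,\calO_A)$ by $\chi'$.

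Let $G$ be the Coxeter group $H_n$, where $n=3$ or $4$. Its root lattice $\Lambda$ is a free $\fro$-module of rank $n$, with roots of norm 2. Put $M=A\otimes_\fro\Lambda$. The representations $V=\Lambda\otimes_\chi k$ and $V'=\Lambda\otimes_{\chi'}k$ are irreducible and not isomorphic, and
\begin{equation}\label{lie}
\Lie M=V\otimes\Lie A,\qquad H^1(M,\calO_M)=V'\oplus V'.
\end{equation}
The inner product on $V$ and a volume form on $\Lie A$ give an invariant symplectic form $\omega$. The group $G$ contains $-1$, and all its reflections are conjugate. Each root $\alpha$ has a unit as inner product with some other root. So $\alpha^\vee=(\alpha,\cdot)$ maps $\Lambda$ onto $\fro$, and the fixed locus of the reflection in $\alpha$ is the abelian subvariety $A\otimes\alpha^\perp$.

\subsection{Notation}\label{not}
In all five cases write $\dim M=2n$, let $\pi:M\to Z=M/G$ be the quotient map, and denote tangent sheaves by $\Theta$. The variety $Z$ is Cohen--Macaulay with trivial dualizing sheaf.

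A {\it reflection} is a non-trivial symplectic automorphism of finite order which fixes a subvariety of codimension 2 pointwise. The reflections in $G$ are conjugate involutions. Fix one of them, $s$. Let $S$ be its fixed locus and $G_S$ the stabilizer of $S$.

Fixed loci of subgroups of $G$ are symplectic. Hence there is an open set $Z^\circ\subset Z$, with complement of codimension at least 4, over which every stabilizer is trivial or conjugate to $\langle s\rangle$. The singular locus $\Sigma$ of $Z^\circ$ is a smooth variety along which $Z$ has $A_1$-singularities. It is an \'etale quotient, of degree prime to $p$, of an open subset of $S$ with complement of codimension at least 2. In particular $H^0(\Sigma,\calO_\Sigma)=k$.

Take an invariant ample class on $M$ which is not divisible by $p$. Its multiple by $|G|$ is the class of $\pi^*L$ for an ample line bundle $L$ on $Z$. In case (a) we have $\pi^*L=L_1\boxtimes L_1$ with $L_1$ invariant under $\Gamma$. For our varieties the map $\mathrm{NS}(M)/p\to H^2_{\mathrm{dR}}(M)$ is injective \cite[Corollary 1.4]{O}. So the de Rham class of $\pi^*L$ is not zero.

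\subsection{Lemma}\label{coh}
{\it \begin{itemize}
\item[(i)] $H^i(M,\wedge^j\Theta_M)^G=0$ if $i+j$ is odd or $i=j=1$. Also $H^i(S,\wedge^j\Theta_S)^{G_S}=0$ if $i+j=1$.
\item[(ii)] $H^0(M,\Omega^2_M)^G=k\omega$ and $H^*(Z,\calO_Z)=k[y]/(y^{n+1})$, where $y$ has degree $2$. The restriction of $y^{n-1}$ to $S$ is not zero.
\item[(iii)] $H^2(Z,\bbQ_\ell)$ has dimension $2$.
\item[(iv)] Some point of $M$ has a non-trivial stabilizer which contains no reflection.
\end{itemize}}

\begin{proof}
In case (a), parts (i)--(iii) follow from \ref{known} and the K\"unneth formula. In case (b), the element $-1$ preserves $S$ and acts as $-1$ in odd total degree. The rest of (i)--(iii) follows from \eqref{lie}, from $H^1(M,\overline\bbQ_\ell)=2V+2V'$, and from Steinberg's theorem that the exterior powers of a reflection representation are irreducible and distinct. The class $y$ is a non-degenerate alternating tensor on $V'\oplus V'$, and it remains non-degenerate on the part orthogonal to a root.

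We prove (iv) in case (a). Let $g\in\Gamma$ have order 7 and fix $x\in X$. The stabilizer of $x$ embeds in $\mathrm{SL}(2,k)$ and $\langle g\rangle$ is its own centralizer, so the stabilizer is $\langle g\rangle$. The element $\theta(g)$ is conjugate to its square. It therefore has a fixed point $x'$ at which its eigenvalues differ from those of $g$ at $x$. A reflection fixing $(x,x')$ would conjugate $g$ to $g^{\pm1}$ and exchange the two tangent planes, which is impossible.

For $H_3$, the element $-1$ fixes $2^{12}$ points, and each of the 15 reflections fixes only $2^8$ of them.

For $H_4$, take $g\in G$ with $g^2+g+1=0$. Its fixed locus is $(1-g)M[3]$. For a root $\alpha$, the vector $\alpha-g^{-1}\alpha$ has norm 6, so it is not in $3\Lambda$. Since $\Lambda$ is unimodular, $\alpha^\vee$ maps the fixed locus of $g$ onto $A[3]$. Thus each of the 60 reflections fixes only the fraction $1/81$ of these points.
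\end{proof}

\subsection{Lemma}\label{flat}
{\it \begin{itemize}
\item[(i)] The bundle $\Omega^1_M$ is slope semistable with respect to $\pi^*L$.
\item[(ii)] Let $F$ be a numerically flat $G$-equivariant bundle on $M$ such that $s$ acts trivially on $F|_S$. Then $F$ is trivial as an equivariant bundle.
\end{itemize}}

\begin{proof}
(i) This is clear in case (b). In case (a), by restricting to the fibres of the two projections, it is enough to show that $\Omega^1_X$ is $L_1$-semistable. Suppose that $N\subset\Omega^1_X$ is the destabilizing line bundle. Its class is $\Gamma$-invariant, so $N^2\equiv0\bmod 2p$ by \eqref{h11}. From $c_2(X)=24$ we get $N^2\ge-24$. Hence $N^2\geq0$, and $N$ is effective by Riemann--Roch. This contradicts $H^0(X,\Omega^1_X)=0$.

(ii) Numerically flat bundles of given rank form a bounded family \cite{L2}, and $F$ is defined over a finite field. So two of its Frobenius pull-backs are isomorphic. Consequently some Frobenius pull-back of $F$ becomes trivial on an \'etale cover \cite{LS}.

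In case (a), $M$ is simply connected and has no 1-forms. By Cartier descent $F$ is a trivial bundle. The group $G$ acts on it through a representation which kills the reflections and is therefore trivial.

In case (b), $F$ is trivialized by the multiplication by some integer $m$. It is thus given by a representation of $M[m]\rtimes G$ on its fibre at the origin. The reflections act trivially on this fibre. So the representation kills $G$ and the subgroup schemes $(1-s_\alpha)M[m]=A[m]\otimes\alpha$. These generate $M[m]$.
\end{proof}

\subsection{Lemma}\label{aut}
{\it Let $\gamma$ be an automorphism of $Z$ of finite order which fixes $y$. In case {\rm(b)} assume also that it fixes a subvariety of codimension $2$ pointwise. Then $\gamma$ is the identity.}

\begin{proof}
By purity, the fundamental group of $Z^{\reg}$ is $\pi_1(M)\rtimes G$. The subgroup $\pi_1(M)$ is trivial in case (a). In case (b) it consists of the elements with open centralizer. So it is characteristic, and $\gamma$ lifts to an automorphism $\tilde\gamma$ of $M$ of finite order which normalizes $G$. We show that $\tilde\gamma\in G$.

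(a) The intersection form on $\Pic(M)=\Pic(X)\oplus\Pic(X)$ is the quartic $6D_1^2D_2^2$. By unique factorization $\tilde\gamma$ permutes the two summands, hence the two projections. After multiplying by $\theta$ if necessary, we have $\tilde\gamma=(a,b)$, where $a$ and $b$ normalize $\Gamma$. They are symplectic because $y$ is fixed. They lie in $\Gamma$ because $\Gamma$ is maximal. Thus we may assume $a=1$. Then $b$ centralizes $\Gamma$, and $b=1$.

(b) Choose the lift so that it fixes a subvariety of codimension 2 pointwise. Write it as a group automorphism $\lambda$ followed by the translation by a point $a\in M^G$. The prime factors of the order of $\lambda$ are at most $4n+1<p$, so $\langle\lambda, G\rangle$ acts faithfully and semisimply on $\Lie M$.

The automorphism of $G$ induced by $\lambda$ preserves the character of $V$. It is inner, since the Coxeter diagram has no symmetry. Hence $\lambda$ acts on $V\otimes\Lie A$ as $w\otimes c$ with $w\in G$. The eigenvalue 1 has multiplicity at least $2n-2>n$. If $c$ had distinct eigenvalues, this multiplicity would be at most $n$. The same bound holds if $c$ is a scalar other than $\pm1$, because $w$ is orthogonal. So $\lambda\in G$, and $\lambda$ is the identity or the reflection in a root $\alpha$.

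As $\tilde\gamma$ has a fixed point, $a$ lies in $(1-\lambda)M$, which is $0$ or $A\otimes\alpha$. Some root has a unit as inner product with $\alpha$, so $A\otimes\alpha$ meets $M^G$ only in $0$. Thus $a=0$.
\end{proof}

\section{Deformations of the quotient}

\subsection{Lemma}\label{first}
{\it On $Z^\circ$ the sheaf $\bbT^1=\calE xt^1(\Omega^1_Z,\calO_Z)$ is isomorphic to $\calO_\Sigma$. The space of first order deformations of $Z$ has dimension at most one, and $L$ does not extend to a non-trivial first order deformation.}

\begin{proof}
Put $\Omega^{[1]}=(\pi_*\Omega^1_M)^G$. At a point of $S$ choose coordinates such that $s$ changes the signs of the first two, $u$ and $v$, and fixes the others. The cokernel of the inclusion $\Omega^1_Z\to\Omega^{[1]}$ is generated by $u\,dv-v\,du$ and killed by $u^2,uv,v^2$. Send an invariant form $\beta$ to the ratio of $d\beta$ and $\omega$ on the $(-1)$-eigenplanes of $s$ along $S$. This gives an exact sequence on $Z^\circ$,
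\begin{equation}\label{seq}
0\to\Omega^1_Z\to\Omega^{[1]}\to\calO_\Sigma\to0.
\end{equation}
Since $Z$ is Gorenstein and $\Omega^{[1]}$ is Cohen--Macaulay, the connecting map yields
\[\bbT^1\cong\calE xt^2(\calO_\Sigma,\calO_Z)\cong\omega_\Sigma\cong\calO_\Sigma.\]
A first order deformation $\eta$ is determined by its restriction to $Z^\circ$, and
\[H^1(Z^\circ,\Theta_Z)=H^1(M,\Theta_M)^G=0.\]
So $\eta$ is determined by its image $\bar\eta$ in $H^0(\Sigma,\bbT^1)=k$.

As $H^1(M,\Omega^1_M)^G=0$, the bundle $\pi^*L$ has an invariant connection. Its curvature is $\lambda\omega$, and $\lambda\ne0$ because the de Rham class of $\pi^*L$ is not zero. The connection forms with respect to local trivializations of $L$ are sections of $\Omega^{[1]}$ with image $\lambda$ in $\calO_\Sigma$. Therefore the Atiyah class of $L$ in $H^1(Z^\circ,\Omega^1_Z)$ is the coboundary of $\pm\lambda$ in \eqref{seq}.

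The obstruction to extending $L$ is the Yoneda product of $\eta$ with the Atiyah class. On $Z^\circ$ it is thus the image of $\pm\lambda\bar\eta$ under the Gysin map
\[H^0(\Sigma,\omega_\Sigma)=\Ext^2_{Z^\circ}(\calO_\Sigma,\omega_Z)\to H^2(Z^\circ,\omega_Z).\]
We check that this map is not zero. By functoriality of the trace, its image contains the image of
\[H^0(S,\omega_S)\to H^2(Z,\omega_Z)\to H^2(Z^\circ,\omega_Z).\]
The first arrow is Serre dual to the restriction $H^{2n-2}(Z,\calO_Z)\to H^{2n-2}(S,\calO_S)$, which is not zero by Lemma \ref{coh}. The second is injective because $Z\setminus Z^\circ$ has codimension at least 4.
\end{proof}

\subsection{The skew group algebra}\label{skew}
To find a deformation of $Z$ we deform the sheaf of algebras $\calA=\pi_*\calO_M\rtimes G$. If $e=|G|^{-1}\sum g$, then $e\calA e=\calO_Z$ and $\calA e=\pi_*\calO_M$. Moreover $\calA=\calE nd_{\calO_Z}(\calA e)$, since both sides are reflexive and they agree in codimension one.

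Choose a finite affine open cover $\{U_i\}$ of $Z$, and put $U_I=\bigcap_{i\in I}U_i$ for non-empty sets $I$ of indices. Following Gerstenhaber and Schack, form the single algebra
\[\calA^!=\bigoplus_{I\supset J}\calA(U_I)\,\epsilon_{IJ},\]
in which the $\epsilon_{IJ}$ multiply as matrix units and the coefficients are restricted. By their comparison theorem \cite{GS}, its Hochschild cohomology is that of the diagram of algebras $\calA(U_I)$. This gives a spectral sequence
\[H^i(Z,\calH^j)\Rightarrow HH^{i+j}(\calA^!),\]
where $\calH^j$ is the coherent sheaf with $\calH^j(U)=HH^j(\calA(U))$ for affine $U$. As $p\nmid|G|$, the usual Koszul computation (see \cite{GK}, \cite{NS}) gives
\[\calH^j=\Big(\pi_*\bigoplus_{g\in G}\ \bigoplus_{F\subset M^g}\wedge^{j-\mathrm{codim}\,F}\Theta_F\otimes\det N_{F/M}\Big)^G,\]
where $F$ runs through the components of the fixed locus. The form $\omega$ trivializes $\det N_{F/M}$. For $j\le3$ only the identity and the reflections contribute. By Lemma \ref{coh}(i), all terms of total degree 3 in the spectral sequence vanish. Hence $HH^3(\calA^!)=0$, and the map
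\begin{equation}\label{edge}
HH^2(\calA^!)\to H^0(Z,\calH^2)=H^0(M,\wedge^2\Theta_M)^G\oplus H^0(S,\calO_S)
\end{equation}
is surjective.

Let $B$ be a flat deformation of $\calA^!$ over a local Artin $W$-algebra with residue field $k$. Lift the orthogonal idempotents $e\epsilon_{II}$ and $(1-e)\epsilon_{II}$ to orthogonal idempotents $e_I$ and $e_I'$. Then $\calO_I=e_IBe_I$ is a flat deformation of $\calO_Z(U_I)$. For $I\supset J$ the $\calO_I$-module $e_IBe_J$ is free on any element $u$ lifting 1. The rule $ub=\rho(b)u$ defines a homomorphism $\rho:\calO_J\to\calO_I$.

Call $B$ {\it central} if all the $\calO_I$ are commutative. In this case the maps $\rho$ do not depend on $u$, so they are transitive. The schemes $\mathrm{Spec}\,\calO_I$ then glue to a flat deformation of $Z$.

\subsection{Lemma}\label{central}
{\it There is a formal central deformation of $\calA^!$ over $W[[t]]$ whose class over $k[t]/(t^2)$ has a non-zero component in the summand $H^0(S,\calO_S)$ of \eqref{edge}.}

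\begin{proof}
We first show that a central deformation extends to a central one over any small extension of its base. It has some flat extension because $HH^3(\calA^!)=0$. The commutators in the extended rings $\calO_I$ define a skew biderivation of $\calO_Z$. Since $\pi$ is \'etale in codimension one, it is the restriction of the bracket $\{\ ,\ \}$ of an invariant bivector field on $M$. The formula
\[(fg,\ f'g')\mapsto\tfrac12\{f,g(f')\}\,gg'\qquad(f,f'\in\calO_M,\ g,g'\in G)\]
defines a Hochschild cocycle on $\calA$ which commutes with restriction. So it defines a cocycle on $\calA^!$. Subtracting it from the multiplication makes the extension central. The class of this cocycle lies in the first summand of \eqref{edge}.

Now choose a deformation over $k[t]/(t^2)$ with a non-zero second component in \eqref{edge}. Make it central in the way just described, and extend it successively over the rings $W[t]/(p,t)^m$.
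\end{proof}

\subsection{Lemma}\label{nontriv}
{\it The resulting formal deformation of $Z$ over $W[[t]]$ is not trivial over $k[[t]]$.}

\begin{proof}
Work over $k[[t]]$. Fix $I$ such that $U_I$ contains the generic point of $\Sigma$, and put
\[B_I=(e_I+e'_I)B(e_I+e_I'),\qquad P=B_Ie_I.\]
Then $P$ is an $\calO_I$-module, flat over the base, which deforms $P_0=\calA e(U_I)$. The map $B_I\to\End_{\calO_I}(P)$ is an isomorphism modulo each power of $t$. This follows from the case of the closed fibre by induction and the five lemma.

Suppose that the deformation of $Z$ is trivial. The completed strict henselization of $Z$ at the generic point of $\Sigma$ is the even part $Q$ of a ring $\kappa[[u,v]]$. Let $Q'$ be the odd part. Then $P_0\otimes Q$ is a sum of copies of $Q$ and $Q'$. The corresponding idempotents lift to the completion of $B_I\otimes Q$. So the completion of $P\otimes Q$ is a sum of $Q[[t]]$-modules of rank one. These have depth 3 and are therefore reflexive.

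The class group of $Q[[t]]$ is $\bbZ/2$, so each summand is $Q[[t]]$ or $Q'[[t]]$. Hence the class of $P/t^2P$ in $\Ext^1(P_0,P_0)$ vanishes at the generic point of $\Sigma$. Near this point $P/t^2P$ is a trivial deformation, and so is its endomorphism algebra $B_I/t^2B_I$. This contradicts the choice of the class in Lemma \ref{central}.
\end{proof}

\subsection{Proposition}\label{lift}
{\it The universal deformation ring of $Z$ is a power series ring in one variable over $W$. The pair $(Z,L)$ has a unique lift to a flat projective scheme $\calZ$ over $W$.}

\begin{proof}
Since $H^0(Z,\Theta_Z)=0$, a universal deformation ring exists. By Lemma \ref{first} it is a quotient of $W[[z]]$. Lemma \ref{nontriv} gives a homomorphism from it to $W[[t]]$ under which the image of $z$ is not zero modulo $p$. The composite $W[[z]]\to W[[t]]$ is injective modulo $p$, hence injective. This proves the first assertion.

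We have $H^1(Z,\calO_Z)=0$ and $\dim H^2(Z,\calO_Z)=1$. So the locus over which $L$ extends is defined by one equation $f(z)=0$, and the extension is unique. By Lemma \ref{first} the coefficient of $z$ in $f$ is a unit. Thus $W[[z]]/(f)=W$, and Grothendieck's existence theorem gives $\calZ$.
\end{proof}

\section{The complex fibre}

\subsection{The symplectic form}\label{form}
Let $Y=\calZ\otimes_W\bbC$. The letter $R$ will denote the ring of integers in a finite extension of the fraction field of $W$. The scheme $\calZ_R$ is normal and Gorenstein. Its relative dualizing sheaf is trivial, because this is so on $Z$ and $H^1(Z,\calO_Z)=0$.

A tame quotient singularity is strongly $F$-regular. Inversion of adjunction in mixed characteristic \cite[Theorems A and B]{MSTWW} therefore shows that the pair $(\calZ_R,Z)$ is purely log terminal: every exceptional divisor over $\calZ_R$ has discrepancy greater than $-1$. In particular $Y$ has canonical, hence rational, singularities.

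By Lemma \ref{coh}(ii) and base change, $H^*(Y,\calO_Y)=\bbC[y]/(y^{n+1})$. By Hodge symmetry, the algebra of holomorphic forms on a resolution of $Y$ is generated by a closed 2-form $\sigma$ with $\sigma^n\neq0$. Since $K_Y$ is trivial, $\sigma$ is non-degenerate on $Y^{\reg}$. Thus $Y$ is a symplectic variety. For rational singularities $H^2(Y,\bbQ)$ is a sub-Hodge structure of the cohomology of a resolution, with the same $(2,0)$-part \cite{BL}. It contains $\sigma$, $\bar\sigma$ and $L$, so
\begin{equation}\label{ge3}
3\le b_2(Y)\le\dim IH^2(Y,\bbQ).
\end{equation}

The variety $Y$ is singular. Indeed, let $x$ be a point as in Lemma \ref{coh}(iv). Its stabilizer $G_x$ acts freely in codimension 3 near $x$. By Schlessinger's argument \cite{Sch}, which applies to all tame quotients, the singularity of $Z$ at $\pi(x)$ is rigid. So the completed local ring of $\calZ$ at $\pi(x)$ is the ring of invariants of the lifted linear action of $G_x$ on $W[[x_1,\dots,x_{2n}]]$. This ring is not regular after $p$ is inverted.

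\subsection{Proposition}\label{betti}
{\it The singular locus of $Y$ has codimension at least $4$. The restriction $H^2(Y,\bbQ)\to H^2(Y^{\reg},\bbQ)$ is an isomorphism of spaces of dimension $3$.}

\begin{proof}
\'Etale locally at a point of $\Sigma$, the scheme $\calZ$ has an equation
\[x_1x_2-x_3^2=\varphi,\]
where $\varphi$ is a function of the remaining coordinates and is divisible by $p$. Either $\varphi=0$ everywhere, or there is a largest $m$ such that $p^m$ divides $\varphi$ everywhere. In the second case $\varphi/p^m$ defines a non-zero section of $\bbT^1\cong\calO_\Sigma$. This section has no zeros, so $\varphi/p^m$ is a unit everywhere along $\Sigma$.

Let $T\subset Z$ be the intersection of $2n-3$ general hypersurfaces of large degree. It is a threefold contained in $Z^\circ$, and it meets $\Sigma$ transversally in a smooth connected curve $C$. Lift the hypersurfaces to $\calZ$, and let $T'\subset Y$ be the geometric generic fibre of their intersection.

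The complements of $T$ and $T'$ are unions of $2n-3$ affine open sets. Both $Z$ and a neighbourhood of $T'$ in $Y$ are rational homology manifolds. Artin's vanishing theorem for perverse sheaves gives
\[H^2(T,\bbQ_\ell)=H^2(Z,\bbQ_\ell),\qquad H^2(T',\bbQ_\ell)=IH^2(Y,\bbQ_\ell).\]
The first space has dimension 2 by Lemma \ref{coh}(iii).

If $\varphi=0$, the degeneration of $T'$ to $T$ has no vanishing cycles. Then $IH^2(Y)$ has dimension 2, contrary to \eqref{ge3}. So we are in the second case. Now $Y$ is smooth at all points which specialize into $Z^\circ$, which proves the first assertion. The vanishing cycles form a local system $\Phi$ of rank one on $C$, placed in degree 2. The exact sequence
\[H^2(T,\bbQ_\ell)\to H^2(T',\bbQ_\ell)\to H^0(C,\Phi)\]
shows that $\dim IH^2(Y)\le3$. So equality holds in \eqref{ge3}. Finally $IH^2(Y)=H^2(Y^{\reg})$, because the singular locus has codimension at least 4.
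\end{proof}

\subsection{Proposition}\label{cover}
{\it The variety $Y$ has no non-trivial quasi-\'etale cover.}

\begin{proof}
The degree of a cover could be divisible by $p$, so we specialize a vector bundle instead of the cover. Let $f:Y'\to Y$ be a connected quasi-\'etale cover of degree $r$, defined over the fraction field of some $R$. The reflexive sheaf $f_*\calO_{Y'}$ is semistable of slope zero, since it becomes trivial in codimension one on a Galois closure.

By Langton's theorem, in the form of \cite[Theorem 5.1]{L3}, it extends to a sheaf $\calE$ on $\calZ_R$ whose special fibre $\calE_0$ is slope semistable. Passing to the reflexive hull of $\calE$, we may assume that $\calE_0$ is torsion free. The equivariant reflexive sheaf $F=(\pi^*\calE_0)^{\vee\vee}$ is semistable of slope zero, and $(\pi_*F)^G=\calE_0^{\vee\vee}$. By Lemma \ref{flat}(i) and \cite[Theorem 2.1]{MR}, $F$ is strongly semistable. Bogomolov's inequality \cite[Theorem 3.2]{L1} and the Hodge index theorem give
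\begin{equation}\label{bog}
\ch_2(F)\cdot(\pi^*L)^{2n-2}\le0.
\end{equation}

Let $D\subset Z^\circ$ be a general complete intersection surface of large degree, and lift it to $\calZ_R$. Its generic fibre $D'$ lies in $Y^{\reg}$, over which $f$ is \'etale. Therefore $\chi(D,\calE_0)=r\chi(D,\calO_D)$, and the number
\[\delta=\chi(D,\calE_0^{\vee\vee})-r\chi(D,\calO_D)\]
is the length of $\calE_0^{\vee\vee}/\calE_0$ on $D$.

The surface $\tilde D=\pi^{-1}(D)$ is smooth, and $F$ is locally free on it. Only finitely many points $x\in\tilde D$ have a non-trivial stabilizer. Each such stabilizer is generated by a reflection $s_x$ acting as $-1$ on the tangent plane. The Lefschetz--Riemann--Roch formula, with traces lifted to characteristic zero, gives
\[|G|\,\delta=\ch_2(F)\cdot\tilde D+\frac14\sum_x\big(\tr(s_x|F_x)-r\big).\]
The left side is non-negative. By \eqref{bog}, no term on the right is positive. So all of them vanish.

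Thus $s$ acts trivially on $F|_S$. Also $F$ is locally free and numerically flat, since it is reflexive and strongly semistable with $\ch_1$ and $\ch_2$ of degree zero \cite[Theorem 4.1 and Proposition 5.1]{L2}. By Lemma \ref{flat}(ii), $F$ is trivial. As $\delta=0$, we obtain $\calE_0|_D\cong\calO_D^r$.

Now $H^1(D,\calO_D)=0$, because $Z$ is Cohen--Macaulay and $H^1(Z,\calO_Z)=0$. So the trivialization lifts to $D'$, and $f^{-1}(D')$ has $r$ connected components. But it is a complete intersection of ample divisors in $Y'$ of dimension 2, hence connected. Therefore $r=1$.
\end{proof}

\subsection{Proposition}\label{norefl}
{\it The variety $Y$ has no reflections. In case {\rm(a)} it has no non-trivial symplectic automorphism of finite order.}

\begin{proof}
Let $\gamma$ be a symplectic automorphism of finite order, defined over the fraction field of some $R$. It preserves a generator of the relative dualizing sheaf of $\calZ_R$. So it takes the valuation defined by $Z$ to a divisorial valuation with discrepancy $0$ over $\calZ_R$ and with value 1 on a uniformizer of $R$. This valuation has discrepancy $-1$ for the pair $(\calZ_R,Z)$. By \ref{form} it is not exceptional, so it is the valuation of $Z$.

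By Propositions \ref{betti} and \ref{cover} we have $\Pic(Y)\cong\bbZ$, and so $\gamma^*L\cong L$. The sections of $L^m$ on $\calZ_R$ are the sections on the generic fibre with non-negative valuation along $Z$. After rescaling the isomorphism $\gamma^*L\cong L$, we see that $\gamma$ preserves the graded ring of these sections. Hence $\gamma$ extends to an automorphism of $\calZ_R$.

Its restriction to $Z$ fixes $y$. If $\gamma$ is a reflection, the restriction also fixes a subvariety of codimension 2 pointwise, namely the specialization of such a subvariety of $Y$. By Lemma \ref{aut} the restriction is the identity. Since $H^0(Z,\Theta_Z)=0$, so is $\gamma$.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Deformations of $Y$}\label{defY}
Let $Y'$ be joined to $Y$ by a chain of locally trivial families. Such families are topologically trivial, compatibly with the singular loci \cite[Proposition 5.1]{AV}. So $Y'$ is singular, and Propositions \ref{betti} and \ref{cover} hold for $Y'$.

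Proposition \ref{norefl} holds for $Y'$ as well. A symplectic automorphism of finite order fixes the symplectic form, its conjugate and a K\"ahler class, so it acts trivially on $H^2$. By a theorem of Denisi and Onorati \cite{DO}, the automorphisms acting trivially on $H^2$ form a local system in a locally trivial family of primitive symplectic varieties. For a section of this local system, being a reflection is a closed condition by semicontinuity of dimension. It is also open, since the fixed locus is smooth over the base inside the smooth locus, and the singular locus has codimension at least 4.

Suppose that $Y'$ is projective. It is terminal, because its singular locus has codimension at least 4 \cite{N1}. The class of a Weil divisor lies in $H^2(Y'^{\reg},\bbQ)=H^2(Y',\bbQ)$ and has type $(1,1)$. So it is a multiple of an ample class. As $H^1(Y',\calO)=0$, the variety $Y'$ is $\bbQ$-factorial of Picard number one.

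In particular this applies to $Y$. Together with \ref{form} and Propositions \ref{betti} and \ref{cover}, it proves (i) and (ii).

\subsection{The commensurability class}
Consider the projective varieties $Y'/H$, where $Y'$ is as in \ref{defY} and $H$ is a finite group of symplectic automorphisms. Since $H$ contains no reflections, $Y'/H$ is smooth in codimension 3. It is therefore terminal and $\bbQ$-factorial of Picard number one. It is singular, for otherwise $Y'$ would be smooth by purity. To prove (iii), we show that this class of varieties is closed under the three operations.

(1) Take a locally trivial family over a disc with one fibre $Y'/H$. By topological triviality the cover $Y'^{\reg}\to Y'^{\reg}/H$ extends over the disc. The normalization of the family in this cover is again locally trivial. So all fibres have the required form.

(2) Let a projective symplectic variety be birational to $Y'/H$. Its $\bbQ$-factorial terminalization and $Y'/H$ are birational minimal models, so they are isomorphic in codimension one. Both have Picard number one. Hence they are isomorphic, and the terminalization contracts nothing.

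(3) Since $Y'$ has no non-trivial quasi-\'etale cover, each quasi-\'etale cover of $Y'/H$ is the quotient of $Y'$ by a subgroup of $H$. Suppose instead that $Y'/H$ is a quasi-\'etale cover of a symplectic variety $Y''$. The Galois closure of $Y'\to Y''$ is quasi-\'etale over $Y'$, so it equals $Y'$. The Galois group preserves the pull-back of the symplectic form of $Y''$. Thus $Y''$ has the required form. This proves (iii).

\subsection{The three fourfolds}
It remains to distinguish the varieties in case (a). For them $H$ is always trivial, so commensurability means deformation equivalence. Their singularities are isolated. For $\xi\in H^2(Y)$, form the number $c_2\cdot\xi^2$ on a resolution. We use the simultaneous resolution, the local Torelli theorem and the Fujiki relation for locally trivial families \cite[\S\S 4, 5]{BL}. The quadratic form $c_2\cdot\xi^2$ is constant in families and vanishes on the periods for reasons of type. So it is proportional to the Beauville--Bogomolov form. Therefore $(c_2\cdot\xi^2)^2/\xi^4$ does not depend on $\xi$ and is a deformation invariant.

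Put $h=L_1^2$. The Lefschetz--Riemann--Roch formula on $M$ gives
\[\chi(Y,L^m)=\chi(Z,L^m)=\frac1{|G|}\Big(\frac{h^2}4\,m^4+\frac{(\nu+4)h}2\,m^2\Big)+3.\]
By Riemann--Roch on a resolution of $Y$, the two leading coefficients are $L^4/24$ and $c_2\cdot L^2/24$. The invariant is thus $24(\nu+4)^2/|G|$. As $\nu=280$, $120$, $336$, its three values are distinct. This completes the proof. \qed

\subsection{Remark}
A finite symplectic group acting on a complex projective symplectic variety fixes three independent classes in $H^2$. The terminalization of a quotient with reflections therefore has $b_2\ge4$. By Lemma \ref{coh}(iii), our groups fix only two classes. So the pairs $(M,G)$ have no projective lift to characteristic zero. The third class of $Y$ is the vanishing cycle of the singularities along $\Sigma$.

\subsection{Remark}
We have not determined the singularities of $Y$, nor whether its deformation type depends on $p$. Proposition \ref{cover} concerns finite covers only, and we do not prove that $Y^{\reg}$ is simply connected in the classical topology.

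\end{document}
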